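\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\fa}{\mathfrak a}
\newcommand{\sle}{\sqsubseteq}
\newcommand{\sge}{\sqsupseteq}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\sign}{sign}

\title{Polynomial-size semidefinite lifts of the convex hull of rotation matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The convex hull of the orthogonal group $O(n)$ is described by a linear matrix inequality of size $2n$. For the rotation group $SO(n)$ the best previous semidefinite description has size $2^{n-1}$. Exponential size is known to be necessary for descriptions without auxiliary variables, and for descriptions that respect the symmetries of the set.

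We prove that $\conv SO(n)$ nevertheless has an exact positive semidefinite lift of size polynomial in $n$. This settles a question left open by Saunderson, Parrilo and Willsky. More generally, every orbitope of a polar representation of a connected compact Lie group has a lift of size polynomial in the dimension. For any compact invariant convex set in such a representation, the size of the smallest lift equals that of its Cartan section up to an additive polynomial. The proof constructs sum-of-squares certificates by a recursive dimension reduction that preserves orientation.
\end{abstract}

\section{Introduction}

\subsection{Preliminaries and definitions}

A convex set can be used as a constraint in a semidefinite program once it has been written as the projection of a slice of the positive semidefinite cone $\mathbf S^d_+$. The cost of doing so is governed by $d$.

\begin{definition}
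A \emph{psd lift} of size $d$ of a convex set $\mathcal C$ is a representation $\mathcal C=\pi(\mathbf S^d_+\cap L)$ with $L$ an affine subspace and $\pi$ a linear map.
\end{definition}

A compact set described by linear equations and linear matrix inequalities of total size $d$, with auxiliary variables, has a psd lift of size at most $d+1$. A lift is \emph{equivariant} under a group of symmetries of $\mathcal C$ if the group acts on the slice by congruences, compatibly with $\pi$. Fawzi, Saunderson and Parrilo \cite{FSP} studied equivariant lifts of \emph{orbitopes} \cite{SSS}, the convex hulls of group orbits. Two examples from their work lead to our question.

\begin{example}[The parity polytope]
The convex hull of the vectors in $\{-1,1\}^n$ whose entries have product $1$ is
\begin{equation}\label{eq:parity}
\mathrm{PAR}_n=\Bigl\{y\in[-1,1]^n:\ \langle y,r\rangle\le n-2\text{ for all }r\in\{-1,1\}^n\text{ with }\textstyle\prod_i r_i=-1\Bigr\},
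\end{equation}
see \cite{Jer}. For $n\ge8$, every lift that is equivariant under permutations and even sign changes has size at least $\binom{n}{\lceil n/4\rceil}$ \cite{FSP}. Without symmetry size $O(n)$ suffices: one adds the partial products $y_1\cdots y_j$ as variables \cite{CK}. $\lozenge$
\end{example}

\begin{example}[Rotation matrices]
The set $\conv O(n)$ is the unit ball of the operator norm and has a lift of size $2n$. Saunderson, Parrilo and Willsky \cite{SPW} showed that
\begin{equation}\label{eq:SO}
\conv SO(n)=\bigl\{Y:\ \|Y\|_\op\le1,\ \langle Y,R\rangle\le n-2\text{ for all }R\in O(n)\text{ with }\det R=-1\bigr\},
\end{equation}
and gave a lift of size $2^{n-1}$. They proved that for $n\ge4$ a description without auxiliary variables needs size $2^{n-1}+2n$. Since the diagonals of rotation matrices fill out $\mathrm{PAR}_n$, they also deduced from \cite{FSP} that equivariant lifts have exponential size. $\lozenge$
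\end{example}

Whether $\conv SO(n)$ has any psd lift of polynomial size was left open in \cite{SPW}. The short lift of $\mathrm{PAR}_n$ does not carry over directly. It relies on one fixed coordinate system, whereas the matrices in \eqref{eq:SO} cannot be diagonalized simultaneously.

\subsection{Lifts from sums of squares}\label{sec:sos}

Let $X\subset\RR^m$ and let $V$ be a finite-dimensional space of real functions on $X$. As in \cite{FSP}, a function is \emph{$V$-sos} if it is a sum of squares of elements of $V$. Suppose that $V$ contains the affine functions, and put
\[
\mathrm{TH}_V(X)=\bigl\{(\mathcal L(x_1),\dots,\mathcal L(x_m)):\ \mathcal L(1)=1,\ \mathcal L(f^2)\ge0\text{ for all }f\in V\bigr\},
\]
where $\mathcal L$ ranges over linear functionals on the span of the products $fg$ with $f,g\in V$. This is the construction of \cite{Las,GPT}. The set $\mathrm{TH}_V(X)$ contains $\conv X$, and it satisfies every linear inequality whose slack is $V$-sos on $X$. The bilinear forms $(f,g)\mapsto\mathcal L(fg)$ give it a psd lift of size $\dim V$. The functions in $V$ can be arbitrary, and ours will not be polynomials.

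\subsection{Contributions}

\subsubsection{Summary}

We show that $\conv SO(n)$ has a lift of polynomial size. We work with a larger orbitope that has $\conv SO(n)$ as a section. Let
\[
\cJ_n=\{J\in\RR^{2n\times2n}:\ J^\top=-J,\ J^2=-I\}
\]
be the set of orthogonal complex structures. It has two components $\cJ_n^\pm$, on which the Pfaffian equals $\pm1$. The main task is to certify that
\[
k:=\tfrac18\|Q-R\|^2\ge1
\]
whenever $Q$ and $R$ lie in different components. There are three steps.
\begin{itemize}
\item We construct a cutoff function that separates small values of $k$ from large ones and whose properties have certificates of polynomial size.
\item We map $\cJ_n$ to $\cJ_r$, with $r$ a fixed power of $n$ below $1$, by random Schur complements. These maps keep the two components apart and nearly preserve distances on average when $k$ is small. Together with the cutoff, they give a recursive certificate for an approximate inequality.
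\item We remove the error by combining the cutoff with an algebraic inequality that is useful near the zeros of $k-1$.
\end{itemize}

\subsubsection{Statement of results}

In the following statements $c$ is an absolute constant and $n,m\ge2$.

\begin{theorem}\label{thm:main}
The sets $\conv SO(n)$ and $\conv\cJ_n^\pm$ have psd lifts of size at most $n^c$.
\end{theorem}

This follows from a statement about certificates.

\begin{theorem}\label{thm:cert}
There is a space $V$ of functions on $\cJ_n$ with $\dim V\le n^c$ such that, for every $R\in\cJ_n$, the function $Q\mapsto 2n-4-\langle Q,R\rangle$ is $V$-sos on the component of $\cJ_n$ that does not contain $R$.
\end{theorem}

\paragraph{Polar orbitopes}
An orthogonal representation is \emph{polar} if some linear subspace $\fa$, called a Cartan subspace, meets every orbit and always meets it orthogonally. Examples are the adjoint representations of compact Lie groups and the actions behind the eigenvalue and singular value decompositions. Theorem~\ref{thm:main} supplies the missing cases of the following general result.

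\begin{theorem}\label{thm:polar}
Let $\RR^m$ be a polar representation of a connected compact Lie group $G$, with Cartan subspace $\fa$.
\begin{itemize}
\item[(i)] Every orbitope $\conv(G\cdot x)$ has a psd lift of size at most $m^c$.
\item[(ii)] If $\mathcal C\subset\RR^m$ is compact, convex and $G$-invariant, and $\mathcal C\cap\fa$ has a psd lift of size $d$, then $\mathcal C$ has a psd lift of size at most $d+m^c$.
\end{itemize}
\end{theorem}

Conversely, a lift of $\mathcal C$ restricts to a lift of $\mathcal C\cap\fa$ of the same size. These are existence results. The exponent given by the proof is very large, the construction makes random choices, and we do not bound the bit size of the coefficients.

\paragraph{Related work}
The closest results are those of \cite{SPW,FSP} described above. Kobert and Scheiderer \cite{KS} proved that all polar orbitopes are spectrahedra, with descriptions that in general have exponential size. Bettiol, Kummer and Mendes \cite{BKM} proved the qualitative form of Theorem~\ref{thm:polar}(ii): if $\mathcal C\cap\fa$ has a psd lift, so does $\mathcal C$. For sets defined by eigenvalues or by ordinary singular values, the efficient form is due to Ben-Tal and Nemirovski \cite{BN}; see also \cite{SS}.

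In the other direction, a number of problems are now known to require large lifts even without symmetry. They include the cut polytope \cite{LRS}, constraint satisfaction problems \cite{KL}, and, by a recent preprint, the perfect matching polytope \cite{OAI}. The last example shows that efficient linear optimization, which for $SO(n)$ takes one singular value decomposition, does not imply a small lift.

Several of our tools adapt known ideas. Hrube\v s \cite{Hru} related factorizations of Hamming distance minus one to the complexity of a function separating the rows from the columns. The Schur complement maps appear in Neretin's work on unitary groups \cite{Ner} and in fermionic linear optics \cite{Bra}. Expander walks are used to make Fourier coefficients small in \cite{NN,TS}. Lemma~\ref{lem:weighted} is a form of the certifiable anti-concentration of \cite{KKK,RY}, here with non-polynomial certificates. The last step of Section~\ref{sec:exact} is a simple case of the local-to-global arguments of Scheiderer and Marshall \cite{Sche,Mar}.

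\paragraph{Organization of the paper}
Section~\ref{sec:background} sets up rules for certificates and proves the algebraic inequality. Section~\ref{sec:cutoff} constructs the cutoff, and Section~\ref{sec:reduction} carries out the dimension reduction. Theorems~\ref{thm:main} and~\ref{thm:cert} are proved in Section~\ref{sec:exact}, and Theorem~\ref{thm:polar} in Section~\ref{sec:polar}. The random matrix estimates are in Appendix~\ref{sec:appendix}.

\paragraph{Notations}
We write $\|\cdot\|$ for the Euclidean or Frobenius norm, $\langle\cdot,\cdot\rangle$ for the corresponding inner product, and $\|\cdot\|_\op$ for the operator norm. The letter $C$ denotes a constant independent of $n$, which may change from line to line. Unless stated otherwise, $n$ is sufficiently large.

\section{Background on certificates of polynomial size}\label{sec:background}

\subsection{Basic rules}

We consider functions of $(Q,R)\in\cJ_n\times\cJ_n$, regarding $Q$ as the variable and $R$ as a parameter.

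\begin{definition}
A real or complex function $f(Q,R)$ is a \emph{kernel} if all the functions $f(\cdot,R)$ lie in one space of dimension $n^{O(1)}$. For real kernels we write $f\sge g$, or $g\sle f$, if there is one space $V$ of dimension $n^{O(1)}$ such that $(f-g)(\cdot,R)$ is $V$-sos on $\cJ_n$ for every $R$.
\end{definition}

When a kernel carries further indices or parameters, the spaces may depend on them, but the exponents will not. The following rules are used throughout.
\begin{itemize}
\item A product of boundedly many kernels is a kernel. So is a linear combination of $n^{O(1)}$ kernels, with coefficients depending arbitrarily on $R$. The same operations preserve the property $f\sge0$ if the coefficients are nonnegative. To see this, take products and sums of the spaces.
\item If $\xi$ is a vector of $n^{O(1)}$ kernels and $B$ is a positive semidefinite matrix depending only on $Q$, or only on $R$, then $\xi^*B\xi=\|B^{1/2}\xi\|^2\sge0$.
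\item For two such vectors, $|\langle\xi,\zeta\rangle|^2\sle\|\xi\|^2\|\zeta\|^2$ by Lagrange's identity, and $\|\xi+\zeta\|^2\sle(1+\delta)\|\xi\|^2+(1+\delta^{-1})\|\zeta\|^2$ for $\delta>0$.
\end{itemize}
Put
\[
D=Q-R,\qquad M=I-R^\top Q=RD.
\]
Then $\|M\xi\|^2=\|D\xi\|^2=4\|\xi\|^2-\|(Q+R)\xi\|^2\sle4\|\xi\|^2$.

\subsection{Rounding}

Strict inequalities in boundedly many linear forms can be certified by discretization. A \emph{probe} is a vector $t=\ell(Q)-\ell(R)\in\RR^d$, where $d=O(1)$ and $\ell$ is a fixed linear map with coefficients bounded by $n^{O(1)}$. Its \emph{rounding} at mesh $h\ge n^{-O(1)}$ is $\hat t=[\ell(Q)]-[\ell(R)]$, where $[\cdot]$ rounds each coordinate down to a multiple of $h$. Thus $|t_i-\hat t_i|\le h$, and $\hat t$ takes $n^{O(1)}$ values.

\begin{lemma}\label{lem:round}
Let $t$ be a probe with rounding $\hat t$.
\begin{itemize}
\item[(i)] Every function of $\hat t$ is a kernel, and it is $\sge0$ if it is nonnegative.
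\item[(ii)] Let $f=\sum_j\psi_j(\hat t)\,t^{m_j}e^{\ii\langle s_j,t\rangle}$ be real valued, with $n^{O(1)}$ terms, monomials $t^{m_j}$ of bounded degree, and $|\psi_j|,\|s_j\|\le n^{O(1)}$. Let $\chi$ be a $0/1$-valued function of $\hat t$. If $f\ge n^{-O(1)}$ wherever $\chi=1$, then $\chi f\sge0$.
\end{itemize}
\end{lemma}

\begin{proof}
The values of $[\ell(Q)]$ partition $\cJ_n$ into $n^{O(1)}$ cells. For fixed $R$, a function of $\hat t$ is constant on each cell. The indicator of a cell is its own square, which proves (i).

For (ii), let $g_i$ run over the real and imaginary parts of the functions $\ell(Q)^me^{\ii\langle s_j,\ell(Q)\rangle}$ with $m$ of bounded degree. On each cell $f=\sum_ic_ig_i$, where the $c_i$ depend on $R$ and the cell and satisfy $\sum_i|c_i|\le n^{O(1)}$. Choose $\delta\ge n^{-O(1)}$ so that $\delta\sum_i|c_i|$ never exceeds the assumed lower bound on $f$. The $g_i$ are $n^{O(1)}$-Lipschitz in $\ell(Q)$. Hence we can refine the partition into $n^{O(1)}$ cells $Z$, independently of $R$, on which every $g_i$ varies by at most $\delta$. Fix $Q_Z\in Z$. Then
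\[
1_Zf=\Bigl(f(Q_Z,R)-\delta\sum_i|c_i|\Bigr)1_Z+\sum_i|c_i|\,1_Z\bigl(\delta+\sign(c_i)(g_i-g_i(Q_Z))\bigr).
\]
Let $V$ be spanned by the square roots of the nonnegative functions $1_Z$ and $1_Z(\delta\pm(g_i-g_i(Q_Z)))$. Summing over the cells on which $\chi=1$ shows that $\chi f$ is $V$-sos.
\end{proof}

\subsection{The relative position of two complex structures}

The symmetric and skew-symmetric parts of $M$ are
\[
S=I+\tfrac12(RQ+QR),\qquad A=\tfrac12(RQ-QR).
\]
We have $SR=RS$ and $AR=-RA$. Since $I-M$ is orthogonal, we also have $SA=AS$ and $2S=M^\top M=S^2-A^2$.

Identify $\RR^{2n}$ isometrically with $\CC^n$ so that $R$ is multiplication by $\ii$. Then $S/2$ is a Hermitian matrix $x$, and $A\xi=2\alpha\bar\xi$ for a complex matrix $\alpha$. The entries of $x$ and $\alpha$ are affine in $Q$, so they are kernels. The relations above become
\begin{equation}\label{eq:xalpha}
\alpha^\top=-\alpha,\qquad x\alpha=\alpha x^\top,\qquad\alpha\alpha^*=x-x^2.
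\end{equation}
Let $x_1,\dots,x_n\in[0,1]$ be the eigenvalues of $x$, and define the kernels
\[
k=\sum_ix_i,\qquad u=k-1,\qquad y=\sum_ix_i(1-x_i),\qquad\Delta=\sum_{i\ne j}x_ix_j.
\]
They satisfy
\begin{equation}\label{eq:invariants}
\|M\|^2=8k,\qquad\|S\|^2=8(k-y),\qquad\Delta=u+u^2+y,\qquad 2n-4-\langle Q,R\rangle=4u.
\end{equation}

If $\Pf Q\ne\Pf R$, then some matrix on the segment from $Q$ to $R$ is singular. In that case $R^\top Q$ has eigenvalue $-1$, so some $x_i$ equals $1$ and
\begin{equation}\label{eq:pointwise}
k-y=\sum_ix_i^2\ge1.
\end{equation}
The next lemma makes no assumption on the Pfaffians.

\begin{lemma}\label{lem:local}
We have $0\sle y\sle k$, $k^2\sle2\Delta+1$, and
\begin{equation}\label{eq:local}
u\sge y-14(u^2+y^2).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:xalpha}, each of the matrices
\[
x=x^2+\alpha\alpha^*,\qquad I-x=(I-x)^2+\alpha\alpha^*,\qquad x(I-x)=\alpha\alpha^*
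\]
has the form $BB^*$ for a matrix $B$ of kernels. By the Markov--Luk\'acs theorem, so does $f(x)$ for any fixed polynomial $f\ge0$ on $[0,1]$. Taking traces, and applying Cauchy--Schwarz to pairs of columns of $B$, gives
\begin{equation}\label{eq:traces}
\sum_if(x_i)\sge0,\qquad\sum_if(x_i)^2\sle\Bigl(\sum_if(x_i)\Bigr)^2.
\end{equation}
In particular $0\sle y\sle k$, and $k^2=\Delta+k-y\sle\Delta+(k^2+1)/2$. This proves the first two claims.

Put $p=\sum_ix_i^3(1-x_i)$ and $z=\sum_ix_i^2(1-x_i)^2$. By \eqref{eq:traces} we have $0\sle p\sle y$ and $z\sle y^2$. The matrix $\beta=x\alpha$ is skew-symmetric and $\beta\beta^*=x^3(I-x)$. For any vector $v$,
\[
\|v\|^2\|\beta\|^2-2\|v^*\beta\|^2=2\sum_{i<j<l}|v_i\beta_{jl}+v_j\beta_{li}+v_l\beta_{ij}|^2.
\]
Sum this over the columns $v$ of a matrix $B$ of kernels with $BB^*=x$. We obtain
\[
kp\sge2\sum_ix_i^4(1-x_i)\sge2p-2z.
\]
Hence $p\sle up+2y^2\sle u^2+3y^2$.

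Now let $h(s)=s^2(3-2s)$ and $\nu=\sum_ih(x_i)$. On $[0,1]$ we have $h-h^2\le4s^2(1-s)^2$, so \eqref{eq:traces} gives $\nu^2-\nu\sge-4y^2$. Moreover
\[
k-\nu=\sum_ix_i(1-x_i)(1-2x_i)=y-2p-2z.
\]
The middle expression shows that $-y\sle k-\nu\sle y$, so $(\nu-1)^2\sle2u^2+2y^2$. Therefore
\[
u=(k-\nu)+(\nu^2-\nu)-(\nu-1)^2\sge(y-2u^2-8y^2)-4y^2-(2u^2+2y^2),
\]
which implies \eqref{eq:local}.
\end{proof}

\section{The cutoff theorem}\label{sec:cutoff}

Our estimates will have errors that grow like $k^2$, and $k$ can be as large as $n$. The following kernel lets us suppress them.

\begin{theorem}\label{thm:cutoff}
For every $1\le K\le n$ there is a kernel $b$ such that
\[
0\sle b\sle1,\qquad b\sle\frac{C\Delta}{K^2},\qquad b\sle\frac{C(1+k)}K,\qquad(1-b)k^2\sle CK^2.
\]
The constants and exponents do not depend on $K$.
\end{theorem}

The function $\Delta/(\Delta+K^2)$ satisfies these inequalities pointwise, but our rules do not allow division by $\Delta+K^2$. We will instead estimate $\Delta$ from boundedly many random linear measurements of $D$ and divide by the rounded estimate. For this we must certify that a measurement is rarely much smaller than its typical size.

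\subsection{A distribution with certified Fourier decay}

Let $N=n^6$. Let $s=(j-j')/N$ with $j,j'$ independent and uniform in $\{1,\dots,N\}$, and let
\[
\varphi(t)=\EE_s e^{\ii st}=\Bigl|\frac1N\sum_{j=1}^Ne^{\ii jt/N}\Bigr|^2=\frac{\sin^2(t/2)}{N^2\sin^2(t/2N)}.
\]
For a scalar probe $t$ we have $0\sle\varphi(t)\sle1$, since $1-\varphi(t)=2\,\EE_s\sin^2(st/2)$. For $|t|\le N$ we have $t^2\varphi(t)\le\pi^2$. So Lemma~\ref{lem:round} gives $t^2\varphi(t)\sle10$ for every probe bounded by $N$.

\begin{lemma}\label{lem:walk}
There is a random vector $a\in\RR^{2n}$ that takes $n^{O(1)}$ values and has the following properties.
\begin{itemize}
\item[(i)] $\|a\|\le C\sqrt n$, and $\EE\langle a,\xi\rangle^2\le C\|\xi\|^2$ for all $\xi$.
\item[(ii)] Let $\Psi(z)=\EE\,e^{\ii\langle a,z\rangle}$. If $z=Dw$ for a fixed vector $w$ with $\|w\|\le n^5$, then
\[
0\sle\Psi(z)\sle1,\qquad\|z\|^4\Psi(z)\sle C.
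\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\epsilon$ be uniform on a multiset of $n^{O(1)}$ vectors in $\{-1,1\}^{2n}$ whose coordinates are unbiased and $4$-wise independent \cite{ABI}. With $s$ independent of $\epsilon$, the vector $\omega=s\epsilon$ is uniform on a multiset $\Omega$ of size $n^{O(1)}$. Put
\[
\kappa(z)=\EE_\omega e^{\ii\langle\omega,z\rangle}=\EE_\epsilon\varphi(t),\qquad t=\langle\epsilon,z\rangle,\qquad\rho=\|z\|^2.
\]
Then $0\sle\kappa(z)\sle1$ and $|t|\le N$, and
\[
\rho^2\varphi(t)\sle\varphi(t)(\rho-t^2/3)^2+\tfrac23\rho\,t^2\varphi(t)\sle(\rho-t^2/3)^2+\tfrac{20}3\rho.
\]
Since $\EE t^2=\rho$ and $\EE t^4=3\rho^2-2\sum_iz_i^4$, averaging gives
\begin{equation}\label{eq:kappa}
\rho^2\kappa(z)\sle\tfrac23\rho^2+\tfrac{20}3\rho\sle\tfrac34\rho^2+C.
\end{equation}

We amplify this bound along an expander walk. Equip $\CC^\Omega$ with the inner product of the uniform probability measure, and let $\Pi$ be the projection onto the constants. Choose a symmetric stochastic matrix $W$ on $\Omega$ with $O(1)$ nonzero entries per row and $\|W-\Pi\|_\op\le1/100$. A fixed power of the lazy walk on a bounded-degree expander will do \cite{HLW}. Let $\theta=0.99$, and choose $L=O(\log n)$ with $16n^{20}(0.9)^L\le1$. For $0\le l<L$ let $\Phi_l$ be the diagonal unitary matrix with entries $e^{\ii\theta^l\langle\omega,z\rangle}$. Define
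\[
v_L=\mathbf1,\qquad v_l=W\Phi_lW\,v_{l+1}.
\]
Each entry of $v_l$ is a combination of at most $C^L=n^{O(1)}$ exponentials of linear forms in $Q-R$. It is therefore a kernel, with an exponent independent of $l$. Also $\|v_l\|^2\sle\|v_{l+1}\|^2$, and summing these inequalities gives $\|v_l\|^2\sle1$.

Write $\kappa_l=\kappa(\theta^lz)$. From the identity
\[
W\Phi_lW=\kappa_l\Pi+(W-\Pi)\Phi_lW+\Pi\Phi_l(W-\Pi)
\]
and from $\kappa_l^2\sle\kappa_l$ we get $\|v_l\|^2\sle(1.1\kappa_l+44\cdot10^{-4})\|v_{l+1}\|^2$. Multiply by $\rho^2$ and apply \eqref{eq:kappa} to $\theta^lz$:
\[
\rho^2\|v_l\|^2\sle0.9\,\rho^2\|v_{l+1}\|^2+C\theta^{-4l}.
\]
Add these $L$ inequalities with the constant weights $0.9^l$. Since $\theta^4>0.9$ and $\rho^2\sle16n^{20}$, the result is $\rho^2\|v_0\|^2\sle C$.

Finally, let $\omega'_{L-1},\dots,\omega'_0,\omega_0,\dots,\omega_{L-1}$ be a stationary walk on $\Omega$ with transition matrix $W^2$, and set $a=\sum_l\theta^l(\omega_l-\omega'_l)$. Expanding the matrix products shows that $\|v_0\|^2=\Psi(z)$, which proves (ii). There are $n^{O(1)}$ walks. Every vertex of the walk is uniform on $\Omega$, so (i) follows from the triangle inequality.
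\end{proof}

\subsection{A weighted anti-concentration inequality}

From now on $a$ is the random vector of Lemma~\ref{lem:walk}.

\begin{lemma}\label{lem:weighted}
Let $f_a$ be kernels indexed by the values of $a$, with $0\sle f_a\sle1$. Let $z=\sum_{j=1}^3\lambda_jDw_j$, where $\lambda$ is a probe with $|\lambda_j|=O(n)$ and the $w_j$ are fixed vectors of norm $O(\sqrt n)$. Then
\begin{equation}\label{eq:weighted}
(\EE f_a)^{12}\,\|z\|^2\sle C\bigl(\EE[f_a\langle a,z\rangle^2]+n^{-4}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
We first prove \eqref{eq:weighted} for $z=Dw$, where $w$ is fixed and $\|w\|\le n^2$. Put $\rho=\|z\|^2$. Take independent copies $a_1,\dots,a_6$ of $a$, and round the probe $t=(\langle a_i,z\rangle)_{i\le6}$ at mesh $n^{-2}/100$. Call the numbers $2^jn^{-2}$, $j=0,1,\dots$, \emph{scales}, and let $\tau$ be the smallest scale with $\tau\ge\|\hat t\|$. Only $O(\log n)$ scales occur. We have $\|t\|\le1.1\tau$, and hence $\varphi(t_i/\tau)\ge\cos1.1>0.4$. Lemma~\ref{lem:round} gives, for each scale $\sigma$,
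\begin{equation}\label{eq:scales}
\tau^2\sle C(\|t\|^2+n^{-4}),\qquad1_{\tau=\sigma}\sle3^6\prod_{i=1}^6\varphi(t_i/\sigma).
\end{equation}

Let $\pi_\sigma=\EE\,1_{\tau=\sigma}$. Then $\pi_\sigma\sge0$ and $\sum_\sigma\pi_\sigma=1$. With independent copies $s_1,\dots,s_6$ of $s$, averaging the second inequality in \eqref{eq:scales} gives
\[
\frac{\rho^2}{\sigma^4}\pi_\sigma\sle3^6\,\EE_{s_1,\dots,s_6}\Bigl[\frac{\rho^2}{\sigma^4}\prod_{i=1}^6\Psi(s_iz/\sigma)\Bigr].
\]
Let $\bar s=\max_i|s_i|$. If $\bar s>0$, the bracket is $\sle C\bar s^{-4}$ by Lemma~\ref{lem:walk}. These bounds have bounded expectation, because $\Pr(\bar s\le\delta)\le(3\delta)^6$ for $\delta\ge1/N$. The event $\bar s=0$ has probability $n^{-36}$, and on it the bracket is $\sle16n^{16}$. Thus $\rho^2\pi_\sigma\sle C\sigma^4$. It follows that
\[
\bigl(\rho\,\EE\tau^{-2}\bigr)^2\sle2\sum_{\sigma\le\sigma'}\frac{\rho^2\pi_\sigma}{\sigma^4}\cdot\frac{\sigma^2}{\sigma'^2}\,\pi_{\sigma'}\sle C\sum_{\sigma'}\pi_{\sigma'}=C.
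\]
Since $2g\sle1+g^2$ for any real kernel $g$, we conclude that $\rho\,\EE\tau^{-2}\sle C$.

Put $F=\prod_if_{a_i}$, so that $F^2\sle f_{a_i}\sle1$ for each $i$. By Cauchy--Schwarz and \eqref{eq:scales},
\[
(\EE f_a)^{12}\rho=(\EE F)^2\rho\sle\EE[F^2\tau^2]\cdot\rho\,\EE\tau^{-2}\sle C\,\EE[F^2\tau^2]\sle C\bigl(\EE[f_a\langle a,z\rangle^2]+n^{-4}\bigr).
\]

For the general case, round $\lambda$ at mesh $n^{-10}$ and let $\hat z=\sum_j\hat\lambda_jDw_j$. For each of the $n^{O(1)}$ values of $\hat\lambda$, multiply the inequality just proved by the indicator of that value. The sum of these inequalities is \eqref{eq:weighted} for $\hat z$. By Lemma~\ref{lem:round} we have $(\lambda_j-\hat\lambda_j)^2\sle2n^{-20}$, so both $\|z-\hat z\|^2$ and $\langle a,z-\hat z\rangle^2$ are $\sle Cn^{-18}$. We may therefore replace $\hat z$ by $z$ on both sides, at the cost of a larger $C$.
\end{proof}

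\subsection{Proof of the cutoff theorem}

\begin{proof}[Proof of Theorem~\ref{thm:cutoff}]
Consider the alternating $4$-linear form
\[
P(a_1,a_2,a_3,a_4)=t_{12}t_{34}-t_{13}t_{24}+t_{14}t_{23},\qquad t_{ij}=a_i^\top Da_j.
\]
For $0\le j\le4$, let $\Delta_j(a_1,\dots,a_j)$ be the sum of $P^2$ as the last $4-j$ arguments run over the standard basis. Then $\Delta_4=P^2$, and $\Delta_0$ is $24$ times the sum of the principal $4\times4$ minors of $D$. Since $D^\top D=2S$, the eigenvalues of $D$ are $\pm2\ii\sqrt{x_i}$. Hence $\Delta_0=192\Delta$.

Let $a_1,\dots,a_4$ be independent copies of $a$. Round the probe $t=(t_{ij})_{i<j}$ finely enough that the value $\hat P$ computed from $\hat t$ satisfies $|\hat P^2-P^2|\le1/2$. Define the kernel
\[
\beta=\frac{P^2}{\hat P^2+K^2}.
\]
Lemma~\ref{lem:round}(i) gives $0\sle\beta\sle P^2/K^2$. Pointwise we have $1-\beta\ge n^{-O(1)}$, $(1-\beta)P^2\le K^2+1/2$ and $\beta\le|P|/K\le\|t\|^2/K$. So Lemma~\ref{lem:round}(ii) gives
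\[
\beta\sle1,\qquad(1-\beta)P^2\sle2K^2,\qquad\beta\sle(\|t\|^2+1)/K.
\]

Set $f_4=1-\beta$ and $f_{j-1}=(\EE_{a_j}f_j)^{12}$ for $j=4,3,2,1$, and let $b=1-f_0$. All these kernels are $\sge0$ and $\sle1$. Since $0\sle g\sle1$ implies $1-g^{12}\sle12(1-g)$, we have $b\sle12^4\,\EE\beta$. Lemma~\ref{lem:walk}(i), applied to each argument in turn, gives $\EE P^2\sle C\Delta_0$ and $\EE\|t\|^2\sle C\|D\|^2=8Ck$. This proves the upper bounds on $b$.

Fix $a_1,\dots,a_{j-1}$, and put basis vectors in the last $4-j$ arguments of $P$. As a function of $a_j$, the form $P$ then equals $\langle a_j,z\rangle$ with $z$ as in Lemma~\ref{lem:weighted}. Apply that lemma with the weights $f_j$, and sum over the at most $(2n)^3$ choices of basis vectors:
\[
f_{j-1}\Delta_{j-1}\sle C\bigl(\EE_{a_j}[f_j\Delta_j]+1\bigr).
\]
These four inequalities give $f_0\Delta_0\sle C(\EE[(1-\beta)P^2]+1)\sle CK^2$. The last claim follows because $k^2\sle2\Delta+1$.
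\end{proof}

\section{Dimension reduction}\label{sec:reduction}

In this section we certify \eqref{eq:pointwise} up to a small error. For $\eta\in[0,1]$ define
\[
F_\eta(Q,R)=k-y-1+\eta(1+k).
\]

\begin{theorem}\label{thm:robust}
For every fixed $\eta\in(0,1]$ there is a space $V$ of dimension $n^{O(1)}$ such that, for every $R\in\cJ_n$, the function $F_\eta(\cdot,R)$ is $V$-sos on the component that does not contain $R$.
\end{theorem}

\subsection{Definitions}

Let $r<n$. A \emph{frame} is a pair $(E,T)$, where $E\in\RR^{2n\times2r}$ has orthonormal columns and $T$ is skew-symmetric with $T^\top T=I-EE^\top$. Thus $TE=0$, and $T$ is a complex structure on the orthogonal complement of the range of $E$. For $J\in\cJ_n$ such that $I-TJ$ is invertible, put
\[
X_J=(I-TJ)^{-1}E,\qquad J'=E^\top JX_J.
\]

\begin{lemma}\label{lem:schur}
We have $J'\in\cJ_r$, and the sign $\Pf J'/\Pf J$ depends only on the frame. Whenever $Q'$ and $R'$ are defined,
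\begin{equation}\label{eq:compress}
M':=I-R'^\top Q'=X_R^\top MX_Q.
\end{equation}
\end{lemma}

\begin{proof}
Since $I-TJ=-(J+T)J$, the matrix $J'=-E^\top(J+T)^{-1}E$ is skew-symmetric. From $X_J=E+TJX_J$ we get $E^\top X_J=I$ and $JX_J=EJ'+T^\top X_J$. Hence
\[
X_R^\top R^\top QX_Q=R'^\top Q'+X_R^\top(I-EE^\top)X_Q=R'^\top Q'+X_R^\top X_Q-I.
\]
This is \eqref{eq:compress}. Taking $Q=R=J$ shows that $J'$ is orthogonal.

Use an orthonormal basis whose last $2r$ vectors are the columns of $E$, and let $J_1,T_1$ be the upper left blocks of $J,T$ of size $2n-2r$. The lower right block of $(J+T)^{-1}$ is $-J'=(J')^{-1}$. So $J_1+T_1$ is invertible with Schur complement $J'$, and
\[
\Pf(J+T)=\Pf(J_1+T_1)\Pf J'.
\]
The matrices $J+sT$ and $sJ_1+T_1$ are invertible for $0\le s<1$, being orthogonal matrices plus strict contractions. They are also invertible for $s=1$. Their Pfaffians therefore have constant sign on $[0,1]$, and $\Pf J=\Pf T_1\Pf J'$ in this basis.
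\end{proof}

We expand $X_Q$ around $R$ by means of the matrix
\[
\Gamma=(I-TR)^{-1}TR=(I-TR)^{-1}-I.
\]
Using $Q=R(I-M)$ and $EE^\top=I-(TR)(TR)^\top$, we find
\begin{equation}\label{eq:gamma}
I-TQ=(I-TR)(I+\Gamma M),\qquad X_RX_R^\top=I+\Gamma+\Gamma^\top.
\end{equation}
From now on
\[
r=\lceil n^{1-1/400}\rceil,\qquad\Lambda=n^{1/100}.
\]
The next lemma provides frames for which $\Gamma$ is small on average. It does not involve $Q$.

\begin{lemma}\label{lem:frames}
There is a list of $n^{O(1)}$ frames such that every $R\in\cJ_n$ has a nonempty sublist with the following properties, where $\EE$ is the average over the sublist.
\begin{itemize}
\item[(a)] For each frame in the sublist, $I-TR$ is invertible and $\|(I-TR)^{-1}\|_\op\le\Lambda$.
\item[(b)] $\|\EE\,\Gamma\|_\op\le n^{-1/4}$.
\item[(c)] $\EE\langle\Gamma,Z\rangle^2\le n^{-1/2}\bigl((\tr Z)^2+\|Z\|^2\bigr)$ for every matrix $Z$.
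\item[(d)] $\EE\|X_R^\top ZX_R\|^2\le(1+n^{-1/4})\|Z\|^2$ for every skew-symmetric $Z$ with $ZR=-RZ$.
\end{itemize}
\end{lemma}

\begin{proof}
The proof is given in Appendix~\ref{sec:appendix}.
\end{proof}

The sublist may depend on $R$, because the coefficients of a certificate may.

\subsection{One step of the reduction}

For each frame let $\chi=\chi(Q)$ equal $1$ if the smallest singular value of $I-TQ$ is at least $1/(10\Lambda^2)$, and $0$ otherwise. An expression multiplied by $\chi$ is understood to vanish where $\chi=0$.

\begin{lemma}\label{lem:step}
There are a constant $C_0$ and a kernel $\mu\sge0$ such that, for all $\eta\in[0,1]$,
\[
\mu\cdot\EE\bigl[\chi F_\eta(Q',R')\bigr]\sle F_\eta(Q,R)+C_0n^{-1/15}(1+k).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:invariants} we have $F_\eta=q(M)-(1-\eta)$, where $q$ is the positive semidefinite quadratic form
\[
q(Z)=\tfrac18\bigl(\|\tfrac12(Z+Z^\top)\|^2+\eta\|Z\|^2\bigr).
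\]
Statements about a single frame below are made for those $R$ whose sublist contains it. For these $R$, both $\|\Gamma\|_\op$ and $\|X_R\|_\op$ are at most $\Lambda$.

$\bullet$ \emph{Second-order terms.} Each entry of $M\Gamma M$ or $M\Gamma M^\top$ has the form $\langle\Gamma,\xi\zeta^\top\rangle$, where $\xi$ and $\zeta$ are rows or columns of $M$. By (c) and Cauchy--Schwarz, its mean square is $\sle2n^{-1/2}\|\xi\|^2\|\zeta\|^2$. Summing over the entries gives
\begin{equation}\label{eq:second}
\EE\|M\Gamma M\|^2+\EE\|M\Gamma M^\top\|^2\sle Cn^{-1/2}k^2.
\end{equation}

$\bullet$ \emph{The main term.} Let $G=\Gamma+\Gamma^\top$. By \eqref{eq:gamma} and $2S=M^\top M$,
\[
\|X_R^\top SX_R\|^2=\|S\|^2+2\tr(SGS)+\tfrac14\|MGM^\top\|^2.
\]
Use (b) and \eqref{eq:second} for this expression, and use (d) for $X_R^\top AX_R$. We obtain
\begin{equation}\label{eq:mainterm}
\EE\,q(X_R^\top MX_R)\sle(1+4n^{-1/4})\,q(M)+Cn^{-1/2}k^2.
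\end{equation}

$\bullet$ \emph{The remainder.} By \eqref{eq:gamma} we have $X_Q=X_R-\Gamma MX_Q$, so \eqref{eq:compress} becomes
\[
M'=X_R^\top MX_R-X_R^\top M\Gamma MX_Q.
\]
The matrix $\chi X_Q$ depends only on $Q$ and has operator norm at most $10\Lambda^2$. Hence
\begin{equation}\label{eq:remainder}
\chi\,q(M')\sle(1+n^{-1/5})\,q(X_R^\top MX_R)+Cn^{1/5}\Lambda^6\|M\Gamma M\|^2.
\end{equation}

$\bullet$ \emph{Discarded frames.} Where $\chi=0$, choose a unit vector $w=w(Q)$ such that $\zeta=(I-TQ)w$ has norm at most $1/(10\Lambda^2)$. Elsewhere put $w=\zeta=0$. By \eqref{eq:gamma} we have $(I+\Gamma M)w=(I-TR)^{-1}\zeta$. Multiplying by $I-\Gamma M$ gives
\[
w=\Gamma M\Gamma Mw+(I-\Gamma M)(I-TR)^{-1}\zeta.
\]
The squared norm of the last term is $\sle10\Lambda^4\|\zeta\|^2\sle(1-\chi)/10$. Therefore $1-\chi=\|w\|^2\sle2\Lambda^2\|M\Gamma M\|^2+(1-\chi)/5$, and so
\begin{equation}\label{eq:discard}
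1-\chi\sle3\Lambda^2\|M\Gamma M\|^2.
\end{equation}

We now combine \eqref{eq:second}--\eqref{eq:discard}. Since $n^{1/5}\Lambda^6n^{-1/2}\le n^{-1/5}$ and $q(M)\sle2k\sle1+k^2$, they give
\[
\EE\bigl[\chi F_\eta(Q',R')\bigr]\sle F_\eta(Q,R)+Cn^{-1/5}(1+k^2).
\]
Take $b$ from Theorem~\ref{thm:cutoff} with $K=n^{1/15}$, and multiply by $\mu=1-b$. The last term becomes $\sle Cn^{-1/5}K^2=Cn^{-1/15}$. For the first term on the right,
\[
\mu F_\eta=F_\eta-b\,q(M)+(1-\eta)b\sle F_\eta+b\sle F_\eta+Cn^{-1/15}(1+k).\qedhere
\]
\end{proof}

\subsection{The recursion}

\begin{proof}[Proof of Theorem~\ref{thm:robust}]
Choose a constant $n_0$ such that for $n>n_0$ Lemma~\ref{lem:step} holds, $r\le n/2$, and $\log r\le(1-\frac1{500})\log n$. Enlarge it so that $C_0\sum_{j\ge0}(2^jn_0)^{-1/15}\le\eta/2$. Define $\eta_n=\eta/2$ for $n\le n_0$, and $\eta_n=\eta_r+C_0n^{-1/15}$ for $n>n_0$. Then $\eta_n\le\eta$ for all $n$. We construct spaces $V_n$ such that $F_{\eta_n}(\cdot,R)$ is $V_n$-sos on the component opposite to $R$. This suffices because $1+k\sge0$.

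For $n\le n_0$, inequality \eqref{eq:pointwise} gives $F_{\eta_n}\ge\eta/2$ on opposite components. The proof of Lemma~\ref{lem:round}(ii), applied on each component with the $g_i$ the monomials of degree at most two in $Q$, gives a space $V_n$ of bounded dimension.

Let $n>n_0$. By Lemma~\ref{lem:step},
\[
F_{\eta_n}(Q,R)=\sigma+\mu\cdot\EE\bigl[\chi F_{\eta_r}(Q',R')\bigr],
\]
where $\sigma$ and $\mu$ are $U$-sos for one space $U$ of dimension $n^{O(1)}$. If $Q$ and $R$ lie in opposite components, then so do $Q'$ and $R'$, by Lemma~\ref{lem:schur}. We can therefore let $V_n$ be spanned by $U$ and the functions $Q\mapsto g(Q)\chi(Q)f(Q')$, for $g\in U$, $f\in V_r$ and all frames in the list. Then $\dim V_n\le n^C\dim V_r$. The logarithms of the successive dimensions $n,r,\dots$ decrease geometrically, so $\log\dim V_n\le500\,C\log n+O(1)$.
\end{proof}

\section{The exact lifts}\label{sec:exact}

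\subsection{Removing the error}

\begin{proof}[Proof of Theorem~\ref{thm:cert}]
It is enough to treat large $n$. Adding the same diagonal block to $Q$ and $R$ does not change $k$, so smaller dimensions follow by restriction. In this proof $\sge$ refers to certificates that hold on the component opposite to $R$. All the rules of Section~\ref{sec:background} remain valid. By \eqref{eq:invariants} we must show that $u\sge0$.

$\bullet$ \emph{Eliminating $y$.} Theorem~\ref{thm:robust} with $\eta=10^{-3}$ states that $y\sle(1+\eta)u+2\eta$. Since $y\sge0$, this gives $u\sge-2\eta$. Multiplying it by $y$ gives $y^2\sle\frac12y^2+2u^2+2\eta y$, that is, $y^2\sle4u^2+4\eta y$. Substituting in \eqref{eq:local} yields $u+70u^2\sge y/2$. As $\Delta=u+u^2+y$, we have shown that
\begin{equation}\label{eq:two}
1+140u\sge0,\qquad u(1+70u)\sge\Delta/3.
\end{equation}

$\bullet$ \emph{Passing to bounded variables.} Let $\varepsilon=10^{-4}$. Apply Theorem~\ref{thm:cutoff} with a constant $K$ so large that $b\sle\varepsilon\Delta$ and $b\sle\varepsilon(1+k)$. Put $v=(1-b)u$. Then $v\sle(1-b)k^2\sle B$ for a constant $B$. By \eqref{eq:two}, each of the following polynomials in $(b,v)$ is $\sge0$:
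\begin{equation}\label{eq:generators}
g_1=v(1-b+70v)-\frac{(1-b)^2b}{3\varepsilon},\qquad b,\qquad1-b,\qquad1-b+140v,\qquad B-v.
\end{equation}
Moreover $u\sge b/\varepsilon-2$, so
\[
u=v+bu\sge f(b,v):=v+b^2/\varepsilon-2b.
\]

Now regard $b$ and $v$ as real variables. Let $\mathcal P$ be the set of sums of products of squares and the polynomials \eqref{eq:generators}. It suffices to prove that $f\in\mathcal P$. This is a single polynomial identity, independent of $n$, so substituting our kernels in it gives $f\sge0$.

Let $\cK\subset\RR^2$ be the compact set on which the polynomials \eqref{eq:generators} are nonnegative. Schm\"udgen's theorem \cite{Schm} states that every polynomial that is strictly positive on $\cK$ belongs to $\mathcal P$.

$\bullet$ \emph{Positivity away from the origin.} On $\cK$ we have $v\ge0$. For $b=1$ this follows from $1-b+140v\ge0$. For $b<1$ it follows from $g_1\ge0$, since $1-b+70v\ge(1-b)/2>0$. If $b>2\varepsilon$, or if $b\le2\varepsilon$ and $v\ge1$, then $f>0$. In the remaining case $g_1\ge0$ gives $b\le426\varepsilon v\le v/4$, and so $f\ge v/2$. Hence $f>0$ on $\cK\setminus\{0\}$.

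$\bullet$ \emph{The zero at the origin.} Let $g=(g_1,b,v^2)$, $h_1=1-71v$ and $h_3=1+4970v$. The polynomial $f-g_1h_1-v^2h_3$ vanishes when $b=0$, so it equals $bh_2$ for a polynomial $h_2$. Differentiating in $b$ gives $h_2(0,0)=1/(3\varepsilon)-2>0$. Thus $f=\langle g,h\rangle$, and $h=(h_1,h_2,h_3)$ has positive entries at the origin.

For any skew-symmetric $3\times3$ matrix $\gamma$ we also have $f=\langle g,h+\gamma g\rangle$. At each point of $\cK$, some choice of $\gamma$ makes all entries of $h+\gamma g$ positive. At the origin take $\gamma=0$. At any other point $g$ is nonnegative and nonzero, and $f>0$. So there is a positive vector $h'$ with $\langle g,h'\rangle=f$. Since $h'-h$ is orthogonal to $g$, it has the form $\gamma g$.

Positivity of $h+\gamma g$ is an open condition and is convex in $\gamma$. A partition of unity therefore gives a continuous choice of $\gamma$ on $\cK$, and uniform approximation gives a polynomial choice. By Schm\"udgen's theorem the entries of $h+\gamma g$ then lie in $\mathcal P$. So do the entries of $g$, and hence $f\in\mathcal P$.
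\end{proof}

\subsection{From certificates to lifts}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Add the affine functions to the space $V$ of Theorem~\ref{thm:cert}, and let
\[
\mathcal C=\mathrm{TH}_V(\cJ_n^+)\cap\{Y:\|Y\|_\op\le1\}
\]
in the space of skew-symmetric matrices. By Section~\ref{sec:sos}, this set has a psd lift of polynomial size, contains $\conv\cJ_n^+$, and satisfies $\langle Y,R\rangle\le2n-4$ for all $R\in\cJ_n^-$.

These inequalities, the norm bound and the set $\conv\cJ_n^+$ are all invariant under conjugation by $SO(2n)$. Any $Y\in\mathcal C$ is conjugate under this group to a block diagonal matrix with blocks $y_i\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Testing against block diagonal $R$ shows that $(y_1,\dots,y_n)$ satisfies \eqref{eq:parity}. The vertices of $\mathrm{PAR}_n$ correspond to elements of $\cJ_n^+$, so $Y\in\conv\cJ_n^+$. Thus $\mathcal C=\conv\cJ_n^+$. The other component is conjugate to this one under $O(2n)$.

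The linear map $\iota(Y)=\left(\begin{smallmatrix}0&Y\\-Y^\top&0\end{smallmatrix}\right)$ sends the two components of $O(n)$ into different components of $\cJ_n$. It preserves operator norms and doubles inner products. By \eqref{eq:SO}, the set $\conv SO(n)$ is therefore the preimage under $\iota$ of the convex hull of one component. Restricting the lift to this subspace completes the proof.
\end{proof}

\section{Polar orbitopes}\label{sec:polar}

We use the following facts, which are collected in \cite{KS}. By Dadok's theorem \cite{Dad}, a polar representation of a connected compact group has, apart from a trivial summand, the same orbits as the isotropy representation on $\mathfrak p$ for a Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$ of a real semisimple Lie algebra. Let $\fa_+\subset\fa$ be the closed Weyl chamber, which meets every orbit. Let $(\omega_j)$ be the basis dual to the simple restricted roots, and put
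\[
h_j(Y)=\max_{g\in G}\langle g\cdot\omega_j,Y\rangle.
\]
Kostant's convexity theorem \cite{Kos} implies that, for $x\in\fa_+$,
\begin{equation}\label{eq:kostant}
\conv(G\cdot x)=\{Y:\ h_j(Y)\le\langle\omega_j,x\rangle\text{ for all }j\}.
\end{equation}
A trivial summand only adds linear equations between $Y$ and $x$.

\begin{proof}[Proof of Theorem~\ref{thm:polar}]
We show that the epigraph of each $h_j$ has a semidefinite description of size $m^{O(1)}$. Each $h_j$ involves only one simple factor of $\mathfrak g$, and it is a positive multiple of the largest eigenvalue of a Hermitian matrix depending linearly on $Y$ \cite[Section~4]{KS}. This handles the finitely many exceptional factors. For the classical factors, the functions $h_j$ are as follows, up to positive multiples \cite[Section~8]{KS}.
\begin{itemize}
\item For restricted root systems of type $A$, they are sums of the largest eigenvalues of a Hermitian matrix over $\RR$, $\CC$ or the quaternions.
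\item For types $B$, $C$ and $BC$, they are sums of the largest singular values of a matrix.
\item Type $D_n$ arises from $\mathfrak{so}(n,n)$ and $\mathfrak{so}(2n,\CC)$. These give the action of $SO(n)\times SO(n)$ on square matrices and the action of $SO(2n)$ on skew-symmetric matrices. For $j\le n-2$ the $h_j$ are sums of the largest singular values. The last two are the support functions of the two components of $O(n)$, or of $\cJ_n$, respectively.
\end{itemize}
Sums of the largest eigenvalues or singular values have descriptions of size linear in the order of the matrix \cite{BN}. If a compact convex set has a psd lift of size $d$, then the epigraph of its support function has a description of size $d+1$. This follows from semidefinite duality, after restricting to the smallest face of $\mathbf S^d_+$ that contains the slice. So Theorem~\ref{thm:main} handles the remaining functions.

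There are at most $m$ functions $h_j$, so \eqref{eq:kostant} proves (i). For (ii), note that $\mathcal C$ is the union of the sets $\conv(G\cdot x)$ over $x\in\mathcal C\cap\fa_+$. Make $x$ an auxiliary variable in \eqref{eq:kostant}. Constrain it by the given lift of $\mathcal C\cap\fa$ and by the at most $m$ linear inequalities defining $\fa_+$. This describes $\mathcal C$ with size $d+m^{O(1)}$.
\end{proof}

\section{Conclusion}

The exponential lower bound for equivariant lifts of $\conv SO(n)$ obtained from \cite{FSP,SPW} is caused by the symmetry requirement. Without that requirement the determinant constraint has polynomial cost, and every polar orbitope of a connected group has a small exact lift.

\paragraph{Practical lifts}
Our construction is far too large to be used in computations. It remains open to find the best exponent in Theorem~\ref{thm:main}, and to give an explicit lift with small rational coefficients.

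\paragraph{Partial symmetry}
The parity polytope has small lifts that keep its permutation symmetries, and others that keep its sign symmetries \cite{FSP}. It would be interesting to know which groups of symmetries a polynomial-size lift of $\conv SO(n)$ can keep.

\appendix

\section{Proof of Lemma~\ref{lem:frames}: existence of good frames}\label{sec:appendix}

Fix $R\in\cJ_n$. We first analyze one random frame and then sample. ``With high probability'' means with probability $1-o(1)$.

\begin{lemma}\label{lem:trace}
Let $B$ be a random skew-symmetric matrix with $\|B\|_\op\le1$ whose law is invariant under conjugation by $O(2n)$. Suppose that $\|(I-BR)^{-1}\|_\op\le\Lambda$ with high probability. Then $\Gamma=(I-BR)^{-1}BR$ satisfies $|\tr\Gamma|\le n^{2/3}$ with high probability. Moreover $\langle\Gamma,R\rangle=0$ whenever $\Gamma$ is defined.
\end{lemma}

\begin{proof}
The matrix $\Gamma R^\top=(I-BR)^{-1}B$ is skew-symmetric, which gives the last claim.

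Let $v$ be a uniform unit vector independent of $B$. Let $\Pi$ be the projection onto the plane spanned by $v$ and $Rv$, and put $\tilde R=R(I-2\Pi)\in\cJ_n$. Define $\tilde\Gamma$ from $\tilde R$ in the same way as $\Gamma$, and put $\gamma=v^\top\Gamma v$ and $\tilde\gamma=v^\top\tilde\Gamma v$. The group $O(2n)$ acts transitively on pairs consisting of a complex structure and a unit vector. So every estimate in probability for $(\Gamma,\gamma)$ below also holds for $(\tilde\Gamma,\tilde\gamma)$. In particular both matrices exist and have operator norm at most $\Lambda$ with high probability.

The compression of $\Gamma=(\Gamma R^\top)R$ to the plane is a product of two skew-symmetric $2\times2$ matrices, so it is $\gamma$ times the identity. Since $I-B\tilde R=(I-BR)(I+2\Gamma\Pi)$, we get
\[
\det(I-B\tilde R)=(1+2\gamma)^2\det(I-BR).
\]
The same identity holds with the roles of $R$ and $\tilde R$ exchanged. Also $I+\Gamma+\Gamma^\top=(I+\Gamma)(I-BB^\top)(I+\Gamma)^\top$ is positive semidefinite, so $1+2\gamma\ge0$, and likewise for $\tilde\gamma$. Hence $(1+2\gamma)(1+2\tilde\gamma)=1$, which forces $\gamma\tilde\gamma\le0$.

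Given $B$, the variable $\gamma$ has mean $\tr\Gamma/(2n)$ and variance $O(\|\Gamma\|_\op^2/n)$. By Chebyshev's inequality, with high probability $\gamma$ is within $n^{-0.4}$ of $\tr\Gamma/(2n)$, and $\tilde\gamma$ is within $n^{-0.4}$ of $\tr\tilde\Gamma/(2n)$. The matrix $\Gamma-\tilde\Gamma$ has rank at most two, so the two traces differ by at most $4\Lambda$. Thus $|\gamma|\le|\gamma-\tilde\gamma|\le3n^{-0.4}$, and $|\tr\Gamma|\le8n^{0.6}\le n^{2/3}$.
\end{proof}

Choose $J\in\cJ_n$ from the $O(2n)$-invariant distribution. Let the range of $E$ be a uniformly random $J$-invariant subspace of dimension $2r$, and put $P=I-EE^\top$ and $T=PJ$. Then $(E,T)$ is a frame, and the law of $T$ is invariant under conjugation by $O(2n)$.

\begin{lemma}\label{lem:condition}
With high probability $\|(I-TR)^{-1}\|_\op\le\Lambda/2$.
\end{lemma}

\begin{proof}
Let $\theta=r/(n\log n)$ and $W=JR$. Since $1/\theta\le\Lambda$, Lemma~\ref{lem:trace} applies to $B=(1-\theta)J$. It shows that with high probability
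\[
\sum_\lambda\frac{1-(1-\theta)^2}{|1-(1-\theta)\lambda|^2}=\tr\bigl((I+BR)(I-BR)^{-1}\bigr)\le3n,
\]
where $\lambda$ runs over the eigenvalues of the orthogonal matrix $W$. Each eigenvalue with $|\lambda-1|\le\theta$ contributes at least $1/(4\theta)$. So the real invariant subspace $L$ belonging to these eigenvalues has dimension at most $12\theta n=o(r)$.

Condition on such a $J$. For a fixed unit vector $\xi$, the variable $\|E^\top\xi\|^2$ has the beta distribution with parameters $r$ and $n-r$. It is within $r/(4n)$ of $r/n$ except with probability $e^{-\Omega(r)}$. Take a union bound over a $1/4$-net of the unit sphere of $L$ with at most $9^{\dim L}$ points. It follows that with high probability $\|E^\top\xi\|\ge\frac12\sqrt{r/n}\,\|\xi\|$ for all $\xi\in L$.

Now let $\xi$ be any unit vector with $\delta:=\|\xi-PW\xi\|\le1$. Then $\|E^\top\xi\|\le\delta$ and $\|(I-P)W\xi\|^2\le2\delta$, so $\|\xi-W\xi\|\le3\sqrt\delta$. The component of $\xi$ orthogonal to $L$ therefore has norm at most $3\sqrt\delta/\theta$. Consequently
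\[
\delta\ge\tfrac12\sqrt{r/n}\,\bigl(1-3\sqrt\delta/\theta\bigr)-3\sqrt\delta/\theta.
\]
This gives $\delta\ge\theta^2r/(144n)\ge n^{-3/400}/(144\log^2n)\ge2/\Lambda$. Since $TR=PW$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:frames}]
Let $\mathcal G_R$ be the event that $\|(I-TR)^{-1}\|_\op\le\Lambda/2$ and $|\tr\Gamma|\le n^{2/3}$. By Lemmas~\ref{lem:trace} and~\ref{lem:condition} it has probability at least $1/2$. We first prove (b)--(d), with room to spare, for the random frame conditioned on $\mathcal G_R$.

The conditional law of $\Gamma$ is invariant under conjugation by the stabilizer $U(n)$ of $R$. Under this group, $\RR^{2n\times2n}$ is the sum of the span of $I$ and $R$ and four irreducible real representations. They are the traceless Hermitian and traceless skew-Hermitian matrices, which commute with $R$, and the complex symmetric and complex skew-symmetric matrices, which anticommute with $R$. Each has dimension at least $n(n-1)$.

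Write $\Gamma=\gamma_0I+\Gamma_0$ with $\gamma_0=\tr\Gamma/(2n)$. Then $|\gamma_0|\le n^{-1/3}$, and $\Gamma_0$ is orthogonal to $I$ and $R$. Invariance gives $\EE\,\Gamma_0=0$, which proves (b) with the bound $n^{-1/3}$. The second moment operator of $\Gamma_0$ has trace at most $2n\Lambda^2$, and each of its nonzero eigenvalues has multiplicity at least $n(n-1)$. Its norm is therefore $O(\Lambda^2/n)$. This proves (c) with the factor $O(n^{-2/3})$.

The matrices $Z$ in (d) form the last of the four representations. It has dimension $n(n-1)$, and the orthogonal projection onto it is
\[
\mathcal Q_R(Z)=\tfrac14(Z-Z^\top+RZR-RZ^\top R).
\]
Put $H=I+\Gamma+\Gamma^\top$. By \eqref{eq:gamma} we have $\|X_R^\top ZX_R\|^2=\langle Z,HZH\rangle$. By irreducibility, the mean of this form is a multiple of $\|Z\|^2$. The multiple is the mean trace of the map $Z\mapsto\mathcal Q_R(HZH)$, divided by $n(n-1)$. Since $\tr(RH)=0$, that trace equals
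\[
\tfrac14(\tr H)^2+O(\|H\|^2)=n^2+O(n^{5/3}).
\]
This proves (d) with the factor $1+O(n^{-1/3})$.

It remains to pass to a finite list. Take an $n^{-20}$-net of $\cJ_n$ with $\exp(O(n^2\log n))$ points, and draw $n^{50}$ independent frames. For a net point $R_0$, consider the products of the indicator of $\mathcal G_{R_0}$ with the monomials of degree at most two in the entries of $\Gamma$. These variables are bounded by $n$. By Hoeffding's inequality and a union bound, there is a draw for which all their empirical means, at all net points, are within $n^{-10}$ of their expectations.

Given $R$, choose a net point $R_0$ within distance $n^{-20}$, and take the sublist of frames in $\mathcal G_{R_0}$. On this sublist, replacing $R_0$ by $R$ changes $(I-TR)^{-1}$ by $O(\Lambda^2n^{-20})$, which gives (a). It changes $\mathcal Q_R$ by $O(n^{-20})$. For $\|Z\|\le1$, the expressions averaged in (b)--(d) are polynomials of degree at most two in $\Gamma$ whose coefficients have absolute sum $O(n^4)$. Sampling and moving from $R_0$ to $R$ thus change their averages by $O(n^{-5})$. This is smaller than the room left above, so (b)--(d) hold.
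\end{proof}

\end{document}
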